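\documentclass{amsart}
\usepackage{amssymb}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}{Remark}[section]
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}

\begin{document}

\title[An Invariant Cone and Monotonicity of Entropy]
{An Invariant Cone and a Real Approach to Monotonicity of Entropy:
Concave Unimodal Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37E05, 37B40; Secondary: 37C30}
\keywords{Topological entropy, unimodal maps, transversality,
Schwarzian derivative, invariant cones}

\begin{abstract}
Smania recently proved that the topological entropy of $|x|^{\ell}+c$ is monotone in $c$ for every real $\ell>1$. In this paper, we prove monotonicity of entropy for an infinite dimensional class of unimodal families, defined by a differential inequality. Let $f$ be a concave unimodal map of $[0,1]$ onto itself, and suppose that the Schwarzian derivative $\tau$ of each inverse branch of $f$ is positive and satisfies $-4/(1+t)\le \tau'(t)/\tau(t)\le 4/(1-t)$. We show that periodic critical orbits of $af$ unfold with positive transversality, so the entropy of $af$ is a nondecreasing function of $a$. The map need not be symmetric or analytic, and need not follow a power law at its critical point. This proves the monotonicity conjecture for concave maps with negative Schwarzian derivative whenever the additional inequality holds, and in particular whenever the inverse branches are, up to sign, Pick functions on $(-1,1)$. A parallel theorem holds for translation families. The transfer operator which governs transversality has weights of both signs. We obtain positivity from a cone, defined by two-point inequalities, which its action on functions and their derivatives respects.
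\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

In this paper, we study how the topological entropy of a unimodal map changes when its graph is raised. Let $f:[0,1]\to[0,1]$ be continuous, increasing on $[0,c]$ and decreasing on $[c,1]$, with $f(0)=f(1)=0$ and $f(c)=1$, and put $f_a=af$ for $0<a\le 1$. The {\it monotonicity problem} asks for which $f$ the entropy of $f_a$ is a nondecreasing function of $a$. If $c$ is periodic for $f_a$, with least period $N$, the direction of the bifurcation at $a$ is determined by the sign of
\begin{equation}
\label{1.1}
Q=\sum_{j=0}^{N-1}\frac{f(f_a^j(c))}{(f_a^j)'(a)} .
\end{equation}
The inequality $Q>0$ is called {\it positive transversality}. If it holds at all such parameters, the entropy is monotone.

For the quadratic family, monotonicity is a theorem of Milnor and Thurston \cite{MT}, Douady and Hubbard, and Sullivan; see also \cite{Douady}. The approach through positive transversality is due to Tsujii \cite{Tsujii}. For the family $a\sin \pi x$, see \cite{RvS}. Levin, Shen, and van Strien \cite{LSvS} proved positive transversality for several classes of maps which extend to holomorphic coverings of suitable domains. They also considered $|x|^{\ell_\pm}+c$, with an exponent $\ell_-$ to the left of $0$ and an exponent $\ell_+$ to the right. Their result for this family requires the exponents to be large in terms of the itinerary of the critical point. All of these proofs use complex analysis.

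Monotonicity for $|x|^\ell+c$ with arbitrary real $\ell>1$ was stated by Benedicks and Rodrigues \cite{BR}. Smania \cite{Smania}, who reports that their argument seems incomplete, proved it by real methods, together with density of hyperbolicity. His paper is the closest to ours. It treats that one family, and rests on a long induction which determines the sign of the second derivative of certain iterates.

Some assumption on the shape of $f$ is needed, as the examples in \cite{Zdunik}, \cite{NY}, \cite{Kolyada}, and \cite{Bruin} show. Recall that the Schwarzian derivative is $\cS f=f'''/f'-\frac32(f''/f')^2$. It has been conjectured since the 1990s that the entropy of $af$ is monotone whenever $f$ is $C^3$, concave, symmetric about $c$, and satisfies $\cS f<0$; see the introduction of \cite{BvS}. The point of the conjecture is that monotonicity should follow from differential inequalities on the real line. As far as we know, no criterion of this kind has been established for smooth unimodal maps.

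Our main result (Theorem~\ref{thm:6.2}) is such a criterion. Let $f$ be concave, of class $C^1$ on $(0,1)$ and of class $C^4$ on $(0,1)\setminus\{c\}$. On each side of $c$, let $\tau$ denote the Schwarzian derivative of the inverse of $f$, so that $\tau(f(x))=-\cS f(x)/f'(x)^2$. We prove that if, on both sides,
\begin{equation}
\label{1.2}
\tau(t)>0\quad\text{and}\quad
-\frac{4}{1+t}\le\frac{\tau'(t)}{\tau(t)}\le\frac{4}{1-t},
\qquad 0<t<1,
\end{equation}
then $Q>0$ whenever $c$ is periodic, and the entropy of $af$ is nondecreasing in $a$. The first condition in \eqref{1.2} is the hypothesis $\cS f<0$ of the conjecture. The second is an additional hypothesis, so we do not prove the conjecture in full. On the other hand, we assume no relation at all between the two sides of $f$. Theorem~\ref{thm:6.1} is the corresponding result for families $G(x)-a$ with $G$ convex.

Condition \eqref{1.2} is satisfied by all power laws, for which $\tau'/\tau=2/(1-t)$, and by $\sin\pi x$. More generally, it holds whenever the inverse branches of $f$ are, up to sign, Pick functions on $(-1,1)$. Thus one argument covers the quadratic and sine families, the monotonicity theorem of \cite{Smania}, and the family $|x|^{\ell_\pm}+c$ for all $\ell_\pm>1$. It also applies to polynomials with nonreal critical points such as $x^2+x^4$, to certain maps with flat critical points, and to maps which are only $C^4$.

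We now describe the method. As in \cite{Smania}, we place the critical value at $0$, call the resulting map $T$, and study sums of inverse derivatives up to a first return. We take two further devices from that paper: differentiating such a sum with respect to its initial point, and moving an orbit segment until it closes up to a periodic orbit. The sums have the form
\begin{equation*}
V_m=X+LX+\cdots+L^{m-1}X,\qquad (Lv)(z)=\frac{v(T(z))}{T'(z)},
\end{equation*}
where $X$ is a positive polynomial, and $Q$ is a positive multiple of $V_N(0)$. Because $T'$ changes sign, $L$ does not preserve the cone of nonnegative functions. We therefore follow both the value $v$ of a sum and the negative $e$ of its derivative, and consider the cone defined by
\begin{equation}
\label{1.3}
e(y)\ge0,\qquad e(y_1)+e(y_2)+2\,\frac{v(y_2)-v(y_1)}{y_2-y_1}\ge0 .
\end{equation}
If the points $y_i$ move with velocities $v(y_i)$ and carry tangent vectors $dy_i$ which shrink at the rates $e(y_i)$, the second inequality says that the M\"obius invariant $(y_2-y_1)^2/|dy_1\,dy_2|$ does not decrease. It is thus a projective analogue of the expansive motions of Connelly, Demaine, and Rote \cite{CDR}. The main step is to show that \eqref{1.3} propagates backward along every orbit segment which ends at its lowest point. This replaces the sign theorem of \cite{Smania}, and no result of that paper is needed.

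The paper is arranged in the following way. Section~\ref{sec:notation} lists our hypotheses on $T$ and some standard facts about interval maps. In Section~\ref{sec:branches}, we turn the hypothesis on the Schwarzian derivative into two-point estimates. These are used in Section~\ref{sec:cone} to establish \eqref{1.3}, assuming a positivity property of higher orbits. Section~\ref{sec:positive} removes this assumption and proves that $V_N(0)>0$. The monotonicity theorems are deduced in Section~\ref{sec:entropy}, and Section~\ref{sec:examples} treats Pick functions and gives examples.

The bounds on $\tau'/\tau$ enter the proof only through Lemma~\ref{lem:3.1}. Whether they can be omitted, at least for symmetric maps, is the part of the conjecture which remains open.

\section{Notation and Preliminaries}
\label{sec:notation}

Until the end of Section~\ref{sec:positive}, we work with a single map $T$ of an interval $I=[0,M]$ into itself and a single function $X$. Assume

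(H1): $T$ is convex and of class $C^1$, and $T(0)=M$. It vanishes at exactly one point $b\in(0,M]$, it satisfies $T'(b)=0$, and it is of class $C^4$ on $I\setminus\{b\}$.

(H2): The point $0$ is periodic for $T$, with least period $N\ge2$.

(H3): The Schwarzian derivative $\sigma$ of each inverse branch of $T$ satisfies
\begin{equation}
\label{2.1}
\sigma(y)>0,\qquad \sigma'(y)\le0,\qquad (y^4\sigma(y))'\ge0
\end{equation}
at all points $y>0$ of its domain.

(H4): $X$ is a polynomial of degree at most $2$, with $X>0$ and $X'\le0$ on $I$.

By convexity, $T'\ne0$ on $I\setminus\{b\}$. Since $T(b)<b$ and $T(M)<M$, convexity also gives
\begin{equation}
\label{2.2}
T(z)<z,\qquad b\le z\le M .
\end{equation}
We put $V_0=E_0=0$ and, for $m\ge1$,
\begin{equation*}
V_m(z)=\sum_{j=0}^{m-1}\frac{X(T^jz)}{(T^j)'(z)},\qquad E_m(z)=-V_m'(z).
\end{equation*}
These functions are defined wherever $(T^{m-1})'\neq0$. If $1\le d\le m$ and $F=T^d$, then at points where also $F'\ne0$, the chain rule gives
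\begin{equation}
\label{2.3}
V_m=V_d+\frac{V_{m-d}\circ F}{F'},\qquad
E_m=E_d+E_{m-d}\circ F+\frac{F''}{F'}\cdot\frac{V_{m-d}\circ F}{F'} .
\end{equation}

Since $\sigma>0$, we have $\cS T<0$ on $I\setminus\{b\}$. Consequently, if $F=T^d$ with $d\ge 1$, the function $|F'|^{-1/2}$ is strictly convex on every interval free of critical points of $F$. The next two lemmas are well known consequences of this; the second is a form of Singer's theorem \cite{Singer}. We include the short proofs.

\begin{lem}
\label{lem:2.1}
Let $F$ be a $C^3$ function on $[x,z]$ with $F'\ne0$ and $\cS F\le0$. Then
\begin{equation*}
\frac{F''(z)}{F'(z)}\le\frac{2F'(z)}{F(z)-F(x)}-\frac{2}{z-x}.
\end{equation*}
\end{lem}
\begin{proof}
Put $h=z-x$ and $\psi=|F'|^{-1/2}$. The assertion is that
\begin{equation*}
1-\frac{h\psi'(z)}{\psi(z)}\le \frac{h}{\psi(z)^2\,|F(z)-F(x)|}.
\end{equation*}
We may assume that the left side is positive. Then the tangent line to $\psi$ at $z$ is positive on $[x,z]$, and it lies below the convex function $\psi$. Hence
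\begin{equation*}
|F(z)-F(x)|=\int_x^z\frac{dt}{\psi(t)^{2}}\le \frac{h}{\psi(z)\,[\psi(z)-h\psi'(z)]},
\end{equation*}
which is the required inequality.
\end{proof}

\begin{lem}
\label{lem:2.2}
If $T^dp=p$ and $p$ is not on the orbit of $0$, then $|(T^d)'(p)|>1$. Moreover, if $T^d$ has no critical point on a nondegenerate compact interval $J$, then $T^d(J)\not\subset J$.
\end{lem}
\begin{proof}
If the first assertion fails, then $F=T^{2d}$ satisfies $0<F'(p)\le1$. The point $p$ is interior to $I$, since $0$ and $M$ are on the orbit of $0$. By strict convexity of $|F'|^{-1/2}$, on one side of $p$ we have $0<F'<1$ up to the first point $q$ which is a critical point of $F$ or an endpoint of $I$. Thus $F^k(q)\to p$. But some iterate of $q$ equals $0$, so $p$ lies on the finite orbit of $0$, a contradiction.

If $T^d(J)\subset J$, then $T^{2d}$ maps $J$ into itself with positive derivative, so it has a fixed point at which its derivative lies in $(0,1]$. The orbit of $0$ has multiplier $0$, so this contradicts the first assertion.
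\end{proof}

We shall also use the following theorem of Ma\~n\'e \cite{Mane}; see Section III.5 of \cite{dMvS}.

\begin{thm}
\label{thm:2.3}
Let $F$ be a $C^2$ map of a compact interval, and let $\Lambda$ be a compact forward invariant set which contains no critical point, and all of whose periodic points have multiplier greater than $1$ in absolute value. Then there are $C>0$ and $\lambda>1$ such that $|(F^k)'|\ge C\lambda^k$ on $\Lambda$ for all $k\ge0$.
\end{thm}

For $p>0$, define
\begin{equation*}
\Lambda_p=\{z\in I: T^jz\ge p\text{ for all }j\ge0\},\qquad
\cP=\{p\in(0,M]: p\in\Lambda_p\}.
\end{equation*}
The set $\Lambda_p$ is compact, forward invariant, and disjoint from the orbit of $0$, which contains $b$. We may alter $T$ near $b$ to make it $C^2$ without changing it near $\Lambda_p$. By Lemma~\ref{lem:2.2}, Theorem~\ref{thm:2.3} therefore applies to $\Lambda_p$. It follows that
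\begin{equation*}
V(z)=\sum_{j=0}^{\infty}\frac{X(T^jz)}{(T^j)'(z)}
\end{equation*}
is continuous on each $\Lambda_p$, where it satisfies
\begin{equation}
\label{2.4}
V=V_m+\frac{V\circ T^m}{(T^m)'},\qquad m\ge0 .
\end{equation}
Since $T^N(0)=0$ and $(T^N)'(0)=0$, we have $T^Nz<z$ for small $z>0$. Hence $\cP$ is a compact subset of $(0,M]$, and $V$ is continuous on $\cP$. Points of $\cP$ will arise in the following way.

\begin{lem}
\label{lem:2.4}
Suppose that $p>0$, that $T^jp\ge p$ for $0<j<d$, and that $T^dp\le p$. If one of these $d$ inequalities is an equality, then $T^dp=p$ and $p\in\cP$.
\end{lem}
\begin{proof}
If $T^jp=p$ with $0<j\le d$, the orbit of $p$ is $\{p,\ldots,T^{j-1}p\}$, and its least element is $p$. In particular, $T^dp\ge p$.
\end{proof}

\section{Estimates for the inverse branches}
\label{sec:branches}

We write an inverse branch of $T$ as $y\mapsto b\pm\varphi(y)$. Then $\varphi$ is increasing and concave, $\varphi(0)=0$, and $\cS\varphi=\sigma$. Put
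\begin{equation*}
n(y)=-\frac{\varphi''(y)}{\varphi'(y)}\ge0 .
\end{equation*}
At $z=b\pm\varphi(y)$, we have $1/T'(z)=\pm\varphi'(y)$ and $T''(z)/T'(z)^2=n(y)$. For two points $0<y_1<y_2$ in the domain of $\varphi$, we set
\begin{equation*}
h=y_2-y_1,\qquad \rho=y_2/y_1,\qquad \Delta=\varphi(y_2)-\varphi(y_1),
\end{equation*}
and define
\begin{equation}
\label{3.1}
\alpha=n(y_1)+\frac2h-\frac{2\varphi'(y_1)}{\Delta},\qquad
\beta=-n(y_2)+\frac2h-\frac{2\varphi'(y_2)}{\Delta}.
\end{equation}
Both quantities vanish when $\varphi$ is a M\"obius map. The purpose of this section is to compare them.

\begin{lem}
\label{lem:3.1}
With this notation, $0\le\beta\le\alpha\le\rho^2\beta$.
\end{lem}
\begin{proof}
For $y_1\le y\le y_2$, let
\begin{equation*}
k(y)=\frac{[\varphi(y_2)-\varphi(y)]\,[\varphi(y)-\varphi(y_1)]}{\Delta\,\varphi'(y)}\ge0 .
\end{equation*}
The functions $(\varphi')^{-1/2}$ and $\varphi\,(\varphi')^{-1/2}$ solve $u''+\frac12\sigma u=0$. Thus $k$ is a product of two solutions of this equation, and so
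\begin{equation}
\label{3.2}
k'''+2\sigma k'+\sigma'k=0 .
\end{equation}
Direct differentiation gives
\begin{gather*}
k(y_1)=k(y_2)=0,\qquad k'(y_1)=1,\qquad k'(y_2)=-1,\\
k''(y_1)=\alpha-2/h,\qquad k''(y_2)=\beta-2/h .
\end{gather*}
Let $P$ be a polynomial of degree at most $2$, so that
\begin{equation}
\label{3.3}
P'(y_1)+P'(y_2)=2\,[P(y_2)-P(y_1)]/h .
\end{equation}
Integrating by parts and using \eqref{3.3}, we find that
\begin{equation*}
\int_{y_1}^{y_2}Pk'''\,dy=\Big[Pk''-P'k'+P''k\Big]_{y_1}^{y_2}=P(y_2)\beta-P(y_1)\alpha .
\end{equation*}
If we instead substitute \eqref{3.2} and integrate by parts once, we obtain
\begin{equation*}
P(y_2)\beta-P(y_1)\alpha=\int_{y_1}^{y_2}k\,(P\sigma'+2P'\sigma)\,dy .
\end{equation*}
For $P=1$ the integrand is $k\sigma'\le0$, and for $P=y^2$ it is $ky^{-2}(y^4\sigma)'\ge0$. Hence $\beta\le\alpha\le\rho^2\beta$. Since $\rho>1$, this forces $\beta\ge0$.
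\end{proof}

\begin{lem}
\label{lem:3.2}
For $y>0$, we have
\begin{equation}
\label{3.4}
0\le n(y)\le n(y)+\frac{2\varphi'(y)}{\varphi(y)}\le\frac2y .
\end{equation}
Also, $\beta\le2/h$ and $\alpha\le2\rho/h$.
\end{lem}
\begin{proof}
To obtain \eqref{3.4}, take $y_2=y$ and let $y_1\to0$ in the inequality $\beta\ge0$. The bound for $\beta$ is clear from \eqref{3.1}. Finally, $\alpha\le n(y_1)+2/h\le2/y_1+2/h=2\rho/h$.
\end{proof}

\section{The cone and its invariance}
\label{sec:cone}

Let $Z$ be a finite subset of $(0,M]$, with least element $s$. For functions $v,e:Z\to\R$ and distinct points $y_1,y_2\in Z$, write
\begin{equation*}
U(y_1,y_2)=e(y_1)+e(y_2)+2\,\frac{v(y_2)-v(y_1)}{y_2-y_1}.
\end{equation*}
We define $K(Z)$ to be the convex cone of all pairs $(v,e)$ such that
\begin{equation*}
v(s)=e(s)=0,\qquad e\ge0,\qquad U(y_1,y_2)\ge0\quad\text{for all }y_1\ne y_2 .
\end{equation*}
The function $v$ may take negative values, but these are controlled by $e$. Indeed, $U(s,y)\ge0$ says that $e(y)+2v(y)/(y-s)\ge0$. Together with $e(y)\ge0$, this gives
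\begin{equation}
\label{4.1}
e(y)+\theta v(y)\ge0,\qquad y\in Z,\quad 0\le\theta\le2/y .
\end{equation}
For $z\in T^{-1}(Z)$, we define, in accordance with the case $d=1$ of \eqref{2.3},
\begin{equation*}
\hat v(z)=X(z)+\frac{v(Tz)}{T'(z)},\qquad
\hat e(z)=-X'(z)+e(Tz)+\frac{T''(z)}{T'(z)^2}\,v(Tz).
\end{equation*}
Let $\hat U$ be formed from $(\hat v,\hat e)$ as $U$ is formed from $(v,e)$.

\begin{lem}
\label{lem:4.1}
If $(v,e)\in K(Z)$, then $\hat e\ge0$ on $T^{-1}(Z)$, and $\hat U(z_1,z_2)\ge0$ for all distinct $z_1,z_2\in T^{-1}(Z)$.
\end{lem}
\begin{proof}
The first assertion follows from (H4), \eqref{3.4}, and \eqref{4.1}. For the second, put $y_i=Tz_i$, $v_i=v(y_i)$, and $e_i=e(y_i)$. The terms of $\hat U$ which involve $X$ cancel, as in \eqref{3.3}.

Suppose first that $z_1<b<z_2$, say $z_1=b-\varphi_1(y_1)$ and $z_2=b+\varphi_2(y_2)$. With $n_i=-\varphi_i''/\varphi_i'$, we have
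\begin{equation*}
\hat U=\sum_{i=1}^2\Big[e_i+\Big(n_i(y_i)+\frac{2\varphi_i'(y_i)}{z_2-z_1}\Big)v_i\Big].
\end{equation*}
Since $z_2-z_1\ge\varphi_i(y_i)$, the coefficient of $v_i$ lies in $[0,2/y_i]$ by \eqref{3.4}. Both terms are therefore nonnegative by \eqref{4.1}.

Now suppose that $z_1$ and $z_2$ lie on the same side of $b$, and number them so that $y_1<y_2$. In the notation of Section~\ref{sec:branches}, on either side,
\begin{align*}
\hat U&=e_1+e_2+n(y_1)v_1+n(y_2)v_2+\frac{2}{\Delta}\,[\varphi'(y_2)v_2-\varphi'(y_1)v_1]\\
&=e_1+e_2+(\alpha-2/h)v_1+(2/h-\beta)v_2\\
&=U(y_1,y_2)+\alpha v_1-\beta v_2 .
\end{align*}
We apply Lemmas~\ref{lem:3.1} and \ref{lem:3.2} in four cases.

(i) If $v_1\ge0$ and $v_2\le v_1$, then $\hat U\ge\alpha v_1-\beta v_2\ge(\alpha-\beta)v_1\ge0$.

(ii) If $0\le v_1\le v_2$, then $\hat U\ge(\alpha-\beta)v_1+(2/h-\beta)(v_2-v_1)\ge0$.

(iii) If $v_1\le0$ and $v_2\le\rho^2v_1$, then $\hat U\ge\alpha v_1-\beta v_2\ge(\alpha-\rho^2\beta)v_1\ge0$.

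(iv) If $v_1\le0$ and $v_2\ge\rho^2v_1$, put $A=2\rho/h-\alpha\ge0$. Using $e_1\ge-2v_1/y_1$, we get
\begin{equation*}
\hat U\ge-Av_1+e_2+(2/h-\beta)v_2 .
\end{equation*}
This is nonnegative if $v_2\ge0$. If $v_2<0$, we also use $e_2\ge-2v_2/y_2$ and
\begin{equation*}
\frac2h-\frac{2}{y_2}-\beta=\frac{2}{\rho h}-\beta\le\frac{A}{\rho^2},
\end{equation*}
to obtain $\hat U\ge A(\rho^{-2}v_2-v_1)\ge0$.
\end{proof}

Lemma~\ref{lem:4.1} does not compare a new point with the least point $s$, which is needed if \eqref{4.1} is to be used again. This comparison will come from the dynamics. We call an orbit segment $z_0,\ldots,z_m$, where $z_j=T^jz_0$ and $m\ge1$, a {\it descent} of length $m$ if
\begin{equation*}
0<z_m<z_j,\qquad 0\le j<m .
\end{equation*}
We say that the descent is {\it above} $t$ if $z_j\ge t$ for $0\le j<m$. The points of a descent are distinct, since otherwise $z_m$ would equal an earlier point. None of $z_0,\ldots,z_{m-1}$ equals $b$. The {\it data} of the descent are the functions $v$ and $e$ on $Z=\{z_0,\ldots,z_m\}$ whose values at $z_j$ are
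\begin{equation*}
v_j=V_{m-j}(z_j),\qquad e_j=E_{m-j}(z_j).
\end{equation*}
The next two lemmas concern the first time $d$ at which an orbit falls below its initial point $z$, that is,
\begin{equation}
\label{4.2}
T^jz>z\quad\text{for }0<j<d,\qquad T^dz<z .
\end{equation}

\begin{lem}
\label{lem:4.2}
Assume \eqref{4.2}. Put $F=T^d$ and $y=F(z)$, and suppose that $y>0$, so that $F'(z)\neq0$.

(a) If $F'(z)>0$ and $0<s<y$, then
\begin{equation*}
\frac{F''(z)}{F'(z)}\le\frac{2F'(z)}{y-s}-\frac{2}{z-s}.
\end{equation*}

(b) If $F'(z)<0$, then
\begin{equation*}
\frac{F''(z)}{F'(z)}\le-\frac{2F'(z)+2}{z-y}.
\end{equation*}
\end{lem}
\begin{proof}
(a) Let $(q,z]$ be the maximal interval of this form on which \eqref{4.2} holds and $F>0$. On it no $T^j$ with $1\le j\le d$ vanishes, so $F'>0$. Suppose that $F(q)>0$. Then $q\ge F(q)>0$, and maximality and Lemma~\ref{lem:2.4} give $F(q)=q$ and $q\in\cP$. Since $F(x)<x$ to the right of $q$, we get $0\le F'(q)\le1$, contrary to Lemma~\ref{lem:2.2}. Thus $F(q)=0$, and there is $x\in(q,z)$ with $F(x)=s$. As $x>F(x)=s$, the result follows from Lemma~\ref{lem:2.1}.

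(b) By Lemma~\ref{lem:2.1}, it is enough to find $x\in[y,z)$ such that $F'\ne0$ on $[x,z]$ and $F(x)=z$. If $F$ has no critical point in $[y,z]$, it is decreasing there, and by Lemma~\ref{lem:2.2} it does not map $[y,z]$ into itself. Hence $F(y)>z$, and $x$ exists.

Otherwise, let $q$ be the largest critical point of $F$ in $[y,z]$. Then $T^jq=0$ for some $1\le j\le d$, and $j<d$ because $F(q)>F(z)>0$. The map $T^j$ takes $(q,z]$ diffeomorphically onto $(0,T^jz]$. Therefore $T^{d-j}$ has no critical point on $(0,T^jz]$ and maps this interval onto $[y,F(q))$. By Lemma~\ref{lem:2.2}, it does not map $[y,T^jz]$ into itself. Hence $F(q)>T^jz>z$, and we can find $x$ in $(q,z)$.
\end{proof}

For $t>0$, we introduce the temporary assumption
\begin{equation}
\label{4.3}
V(p)>0\qquad\text{for all }p\in\cP\text{ with }p>t .
\end{equation}

\begin{lem}
\label{lem:4.3}
Assume \eqref{4.3}. Let $d\ge1$, and suppose that $E_d\ge0$ at the initial point of every descent of length $d$ above $t$. If $z\ge t$ satisfies \eqref{4.2}, then $V_d(z)>0$.
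\end{lem}
\begin{proof}
Since $V_1=X$, we may assume that $d\ge2$. Let $[z,p)$ be the maximal interval of this form on which \eqref{4.2} holds. By \eqref{2.2}, $p<b$. One of the inequalities in \eqref{4.2} therefore becomes an equality at $p$, and Lemma~\ref{lem:2.4} gives $T^dp=p$ and $p\in\cP$. The map $T^{d-1}$ has no critical point on $[z,p]$. Thus $V_d$ is $C^1$ there, and $T^d$ vanishes there at most once. Every other point of $[z,p)$ begins a descent of length $d$ above $t$, so $V_d$ is nonincreasing on $[z,p]$. By \eqref{2.4}, \eqref{4.3}, and Lemma~\ref{lem:2.2},
\begin{equation*}
V_d(z)\ge V_d(p)=V(p)\Big(1-\frac{1}{(T^d)'(p)}\Big)>0 . \qedhere
\end{equation*}
\end{proof}

We can now prove the main result of this section.

\begin{thm}
\label{thm:4.4}
Assume (H1)--(H4) and \eqref{4.3}. Then the data of every descent above $t$ belong to $K(Z)$.
\end{thm}
\begin{proof}
We use induction on the length $m$. For $m=1$, the result is clear, since $v_0=X(z_0)>0$ and $e_0=-X'(z_0)\ge0$. Let $m\ge2$, and put $s=z_m$. By the induction hypothesis, the data of $z_1,\ldots,z_m$ lie in their cone. By \eqref{2.3} and Lemma~\ref{lem:4.1}, it follows that
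\begin{equation}
\label{4.4}
e_0\ge0,\qquad U(z_0,z_j)\ge0\quad\text{for }0<j<m .
\end{equation}
This argument applies to every descent of length $m$ above $t$. Consequently, Lemma~\ref{lem:4.3} is available for all $d\le m$.

It remains to prove that $U(z_0,s)\ge0$, that is,
\begin{equation}
\label{4.5}
e_0\ge-\frac{2v_0}{z_0-s}.
\end{equation}
We may assume that $v_0<0$. Let $d\le m$ be the first index for which $z_d<z_0$, and put $F=T^d$ and $\omega=v_d/F'(z_0)$. By \eqref{2.3}, $v_0=V_d(z_0)+\omega$. By Lemma~\ref{lem:4.3}, $V_d(z_0)>0$. Therefore
\begin{equation*}
\omega<v_0<0 .
\end{equation*}
In particular $v_d\ne0$, so $d<m$ and $s<z_d$. Since $z_0,\ldots,z_d$ is a shorter descent above $t$, we have $E_d(z_0)\ge0$, and \eqref{2.3} gives
\begin{equation}
\label{4.6}
e_0\ge e_d+\frac{F''(z_0)}{F'(z_0)}\,\omega .
\end{equation}

If $F'(z_0)>0$, we insert Lemma~\ref{lem:4.2}(a) into \eqref{4.6} and use $U(z_d,s)\ge0$ to get
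\begin{equation*}
e_0\ge e_d+\frac{2v_d}{z_d-s}-\frac{2\omega}{z_0-s}
\ge-\frac{2\omega}{z_0-s}\ge-\frac{2v_0}{z_0-s}.
\end{equation*}
If $F'(z_0)<0$, we insert Lemma~\ref{lem:4.2}(b) into \eqref{4.6}, and we also use \eqref{4.4} with $j=d$. These give, respectively,
\begin{equation*}
e_0-e_d\ge-\frac{2(v_d+\omega)}{z_0-z_d},\qquad
e_0+e_d\ge\frac{2(v_d-v_0)}{z_0-z_d}.
\end{equation*}
On adding them, we obtain
\begin{equation*}
e_0\ge-\frac{\omega+v_0}{z_0-z_d}\ge-\frac{2v_0}{z_0-z_d}\ge-\frac{2v_0}{z_0-s}.
\end{equation*}
Thus \eqref{4.5} holds in both cases.
\end{proof}

\section{Positivity of the transversality sum}
\label{sec:positive}

In this section, we show that \eqref{4.3} always holds, and deduce that $V_N(0)>0$. Theorem~\ref{thm:4.4} will give information about $V$ across the {\it gaps} of $\Lambda_p$, by which we mean the bounded components of $\R\setminus\Lambda_p$. We first check that such information is enough to control $V$ on $\Lambda_p$.

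\begin{lem}
\label{lem:5.1}
Let $p>0$. If $V(z^+)\le V(z^-)$ for every gap $(z^-,z^+)$ of $\Lambda_p$, then $V$ is nonincreasing on $\Lambda_p$.
\end{lem}
\begin{proof}
Write $\Lambda=\Lambda_p$, and let $C$ denote positive constants which depend only on $T$, $X$, and $p$. By Theorem~\ref{thm:2.3}, there are $k_0\ge1$ and $\delta>0$ such that $|(T^{k_0})'|\ge2$ on the closed $\delta$-neighborhood $W$ of $\Lambda$ in $I$. In particular, $b\notin W$. Along orbit segments in $W$, derivatives grow at a uniform exponential rate. The set $\Lambda$ contains no interval, because the lengths of the images of such an interval would be unbounded. Hence there is $\eta>0$ such that each subinterval of $I$ of length $\delta$ contains an interval of length $\eta$ which misses $\Lambda$.

Let $J=[z,z']$ be a nondegenerate interval with endpoints in $\Lambda$, and let $k\ge0$ be the first integer for which $|T^kz-T^kz'|>\delta$. The intervals $T^jJ$, $j<k$, lie in $W$. Thus $k$ is finite, $T^k$ is a diffeomorphism on $J$, and
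\begin{equation*}
k\le C\big(1+\ln(M/|J|)\big),\qquad \sum_{j<k}|T^jJ|\le C .
\end{equation*}
Since $T''/T'$ is bounded on $W$, the ratio of any two values of $(T^k)'$ on $J$ is at most $C$. This has two consequences.

First, pulling back an interval of length $\eta$ in $T^kJ\setminus\Lambda$, we see that $J$ contains a gap of length at least $\kappa|J|$. Here $\kappa\in(0,1)$ does not depend on $J$.

Second, $|(T^k)'|^{-1}\le C|J|$ on $J$. The functions $V_{k-j}$ are uniformly bounded on $T^jJ$, so repeated use of \eqref{2.3} with $d=1$ gives $|E_k|\le Ck$ on $J$. By \eqref{2.4},
\begin{equation}
\label{5.1}
|V(z')-V(z)|\le C\,|J|\big(1+\ln(M/|J|)\big).
\end{equation}

Now remove from $J$ a gap of length at least $\kappa|J|$, and repeat the operation on each nondegenerate interval which remains. After $r$ steps, there are at most $2^r$ intervals, with endpoints in $\Lambda$ and total length at most $(1-\kappa)^rM$. The right side of \eqref{5.1} is a concave, increasing function of $|J|\in(0,M]$, and $V$ does not increase across the gaps which were removed. Hence
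\begin{equation*}
V(z')-V(z)\le C(1-\kappa)^r\Big(1+r\ln\frac{2}{1-\kappa}\Big).
\end{equation*}
Letting $r\to\infty$ completes the proof.
\end{proof}

\begin{lem}
\label{lem:5.2}
We have $V(p)>0$ for all $p\in\cP$.
\end{lem}
\begin{proof}
Suppose not. Since $\cP$ is compact and $V$ is continuous on it, there is a largest $p\in\cP$ with $V(p)\le0$. Then \eqref{4.3} holds with $t=p$.

Let $(z^-,z^+)$ be a gap of $\Lambda_p$, and let $J$ be its closure. Let $m\ge1$ be the least integer for which $T^mJ$ meets $[0,p)$. The set $H=\{z\in I:Tz<p\}$ is an interval containing $b$, and $T^jJ$ misses $H$ for $j\le m-2$. So $T^{m-1}$ is a diffeomorphism on $J$. Its image meets $H$ and has its endpoints outside $H$. The image therefore contains the closure of $H$, and $T$ maps both endpoints of $H$ to $p$. Since $p\in\Lambda_p$, the preimages of these endpoints in $J$ belong to $\Lambda_p$, and so they are $z^-$ and $z^+$. Thus $T^m$ decreases on $J$ from $p$ to $0$, and then increases to $p$. In particular,
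\begin{equation*}
T^mz^\pm=p,\qquad (T^m)'(z^-)<0<(T^m)'(z^+).
\end{equation*}
Every point of the gap, except for the zero of $T^m$, begins a descent of length $m$ above $p$. By Theorem~\ref{thm:4.4}, $E_m\ge0$ on $J$. Now \eqref{2.4} yields
\begin{equation*}
V(z^+)-V(z^-)=-\int_JE_m\,dz+V(p)\Big[\frac{1}{(T^m)'(z^+)}-\frac{1}{(T^m)'(z^-)}\Big]\le0 .
\end{equation*}

By Lemma~\ref{lem:5.1}, $V$ is nonincreasing on $\Lambda_p$, so $V(Tp)\le V(p)\le0$. On the other hand, $p<b$ by \eqref{2.2}, so $T'(p)<0$. By \eqref{2.4} with $m=1$,
\begin{equation*}
V(Tp)=T'(p)\,[V(p)-X(p)]>0 ,
\end{equation*}
a contradiction.
\end{proof}

\begin{thm}
\label{thm:5.3}
Assume (H1)--(H4). Then $V_N(0)>0$.
\end{thm}
\begin{proof}
The function $V_N$ is $C^1$ near $0$. Choose $\epsilon>0$ so that every $z\in(0,\epsilon]$ satisfies \eqref{4.2} with $d=N$, and $T^Nz>0$. Each such $z$ begins a descent of length $N$. By Lemma~\ref{lem:5.2}, \eqref{4.3} holds for all $t>0$. Hence $E_N\ge0$ on $(0,\epsilon]$ by Theorem~\ref{thm:4.4}, and $V_N(\epsilon)>0$ by Lemma~\ref{lem:4.3}. Therefore $V_N(0)\ge V_N(\epsilon)>0$.
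\end{proof}

\section{Monotonicity of entropy}
\label{sec:entropy}

We now apply Theorem~\ref{thm:5.3} to families of maps. The passage from positive transversality to monotonicity is standard (compare \cite{Tsujii}, \cite{LSvS}, and Section 2 of \cite{Smania}), and we give it for completeness. The {\it lap number} of a piecewise monotone map is the number of its maximal intervals of monotonicity. By a theorem of Misiurewicz and Szlenk \cite{MS}, the entropy of a continuous, piecewise monotone map of a compact interval is the exponential growth rate of the lap numbers of its iterates.

We begin with translation families, which we regard as maps of $[-\infty,\infty]$. Assume

(H5): $G:\R\to\R$ is convex and of class $C^1$, with $G(0)=0$. On $\R\setminus\{0\}$, it is positive and of class $C^4$. The Schwarzian derivative of each of its two inverse branches satisfies \eqref{2.1} on $(0,\infty)$.

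\begin{thm}
\label{thm:6.1}
Assume (H5), and let $G_a=G-a$ for $a\in\R$. If $0$ has least period $N$ for $G_a$, then
\begin{equation}
\label{6.1}
\sum_{j=0}^{N-1}\frac{1}{(G_a^j)'(-a)}>0 .
\end{equation}
There is at most one $a$ for which $0$ is periodic with a prescribed itinerary. The lap number of each iterate of $G_a$, and the entropy of $G_a$, are nondecreasing functions of $a$.
\end{thm}
\begin{proof}
In the coordinate $z=x+a$, the map $G_a$ becomes $T(z)=G(z-a)$, with turning point $b=a$. Take $X=1$, so that the sum in \eqref{6.1} is $V_N(0)$. If $N=1$, it equals $X(0)>0$. If $N\ge2$, then $b>0$, and we put $M=T(0)$. If $M<b$, then $T([0,M])=[T(M),M]$ does not contain $0$. If $M\ge b$ and $T(M)>M$, then the orbit of $M$ is increasing. Neither is compatible with the periodicity of $0$. So $b\le M$, and $T$ maps $[0,M]$ into itself. Thus (H1)--(H4) hold, and \eqref{6.1} follows from Theorem~\ref{thm:5.3}.

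Let $g_{a,-}$ and $g_{a,+}$ be the inverse branches of $T$. They satisfy
\begin{equation}
\label{6.2}
\frac{\partial}{\partial a}g_{a,\pm}(y)=X(g_{a,\pm}(y)),\qquad \frac{db}{da}=X(b).
\end{equation}
For finite words $w$ in the symbols $\pm$, we define $z_w(a)$ recursively. For the empty word, $z_w(a)=b$. The point $z_{\pm w}(a)=g_{a,\pm}(z_w(a))$ is defined exactly when $z_w(a)$ is defined and positive. The points $z_w(a)$ with $|w|<k$ are distinct, and they are precisely the turning points of $T^k$. By \eqref{6.2} and induction,
\begin{equation}
\label{6.3}
z_w'(a)=V_{|w|+1}(z_w(a)).
\end{equation}
If $z_w(a)=0$, then $0$ has least period $|w|+1$, and so $z_w'(a)>0$.

Call a set of parameters an {\it upper interval} if, with any parameter, it contains all larger ones. Suppose that the domain of $z_w$ is an upper interval. Since $z_w'>0$ at each zero of $z_w$, there is at most one zero, and the set where $z_w>0$ is again an upper interval. By induction on $|w|$, this is so for all words. The uniqueness statement follows, and no turning point of an iterate disappears as $a$ increases. The lap numbers, and hence the entropy, are therefore nondecreasing.
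\end{proof}

For the families $af$, we assume

(H6): $f:[0,1]\to[0,1]$ is continuous and concave, $f(0)=f(1)=0$, and $f$ takes the value $1$ at exactly one point $c$. It is of class $C^1$ on $(0,1)$ and of class $C^4$ on $(0,1)\setminus\{c\}$.

(H7): The Schwarzian derivative $\tau$ of each of the inverse branches $f_-^{-1}:(0,1)\to(0,c)$ and $f_+^{-1}:(0,1)\to(c,1)$ satisfies \eqref{1.2}.

\begin{thm}
\label{thm:6.2}
Assume (H6) and (H7), and let $f_a=af$ for $0<a\le1$. If $c$ has least period $N$ for $f_a$, then the sum $Q$ in \eqref{1.1} is positive. There is at most one $a$ for which $c$ is periodic with a prescribed itinerary. The lap number of each iterate of $f_a$, and the entropy of $f_a$, are nondecreasing functions of $a$.
\end{thm}
\begin{proof}
Let $\mu(t)=(1-t)/(1+t)$, which is its own inverse. We use the coordinate
\begin{equation*}
z=\mu(x/a)=\frac{a-x}{a+x}.
\end{equation*}
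In it, $f_a$ becomes $T(z)=\mu(f(x))$, with turning point $b=\mu(c/a)$ and inverse branches
\begin{equation*}
g_{a,\pm}(y)=\mu\big(f_\mp^{-1}(\mu(y))/a\big),\qquad 0<y<1 .
\end{equation*}
Since $\partial z/\partial a=(1-z^2)/(2a)$ for fixed $x$, \eqref{6.2} holds with
\begin{equation*}
X(z)=\frac{1-z^2}{2a}.
\end{equation*}
With $t=\mu(y)$, the Schwarzian derivative $\sigma$ of $g_{a,\pm}$ is given by
\begin{equation}
\label{6.4}
\sigma(y)=\tau(t)\mu'(y)^2=\tfrac14(1+t)^4\tau(t),\qquad
y^4\sigma(y)=\tfrac14(1-t)^4\tau(t).
\end{equation}
Since $t$ decreases as $y$ increases, \eqref{1.2} is equivalent to \eqref{2.1} on $(0,1)$.

We next show that $T$ is convex on $[0,1)$ when $a>c$. We have
\begin{equation*}
T'(z)=\frac{(a+x)^2f'(x)}{a\,(1+f(x))^2},
\end{equation*}
and $x$ is a decreasing function of $z$. It therefore suffices to show that
\begin{equation}
\label{6.5}
f''+2f'\Big(\frac{1}{a+x}-\frac{f'}{1+f}\Big)\le0,\qquad x\in(0,1)\setminus\{c\}.
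\end{equation}
For $x>c$, both terms are nonpositive. For $x<c$, we apply Lemma~\ref{lem:2.1} to $f$ on $[\epsilon,x]$ and let $\epsilon\to0$, obtaining $f''/f'\le2f'/f-2/x$. Since $f''/f'\le0$, it follows that
\begin{equation*}
\frac{f''}{f'}\le\frac{f}{1+f}\cdot\frac{f''}{f'}
\le\frac{2f'}{1+f}-\frac{2f}{x(1+f)}\le\frac{2f'}{1+f}-\frac{2}{a+x}.
\end{equation*}
The last step is equivalent to $af(x)\ge x$, which holds because $f(x)\ge x/c$ by concavity. This proves \eqref{6.5}.

Suppose now that $c$ has least period $N\ge2$ for $f_a$. Then $c<a<1$, so $M=T(0)<1$. As in the preceding proof, $b\le M$ and $T$ maps $[0,M]$ into itself. Hypotheses (H1)--(H4) are satisfied, so $V_N(0)>0$. This is also true for $N=1$, since $X(0)>0$. The argument from \eqref{6.2} onward now applies without change, and gives the assertions about uniqueness, lap numbers, and entropy.

It remains to identify $Q$. Let $w$ be the word of length $N-1$ for which $z_w(a)=0$, and let $x_w=a\mu(z_w)$ be the corresponding point in the original coordinate. Differentiating the identity $f_a^{N-1}(x_w(a))=c$ gives $Q=1-x_w'(a)$. Since $\mu(0)=1$ and $\mu'(0)=-2$, \eqref{6.3} shows that $Q=2az_w'(a)=2aV_N(0)>0$.
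\end{proof}

\section{Pick functions and examples}
\label{sec:examples}

In this last section, we verify our hypotheses for a large class of maps. A nonconstant real function on an open interval $J$ is a {\it Pick function on} $J$ if it extends analytically to $(\C\setminus\R)\cup J$ and the extension maps the upper half plane into itself. Inverse branches of this kind are those which occur in the Epstein class of renormalization theory; see Chapter VI of \cite{dMvS}. By the Nevanlinna representation (see Chapter II of \cite{Donoghue}), a Pick function on $(0,\infty)$ satisfies
\begin{equation}
\label{7.1}
\varphi'(y)=B+\int_{[0,\infty)}\frac{d\nu(r)}{(y+r)^2},\qquad y>0,
\end{equation}
where $B\ge0$ and $\nu$ is a positive measure. In particular, $\varphi$ is increasing and concave.

\begin{lem}
\label{lem:7.1}
If $\varphi$ is a Pick function on $(0,\infty)$ and is not a M\"obius map, then $\sigma=\cS\varphi$ satisfies \eqref{2.1}.
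\end{lem}
\begin{proof}
Fix $y>0$. Take the image of the measure $(y+r)^{-2}d\nu(r)$ under $r\mapsto u=1/(y+r)$, add a mass $B$ at $u=0$, and divide by $\varphi'(y)$. By \eqref{7.1}, the result is a probability measure $\pi$ on $[0,1/y]$. Its moments $m_j$ satisfy
\begin{equation*}
\varphi^{(j+1)}(y)/\varphi'(y)=(-1)^j(j+1)!\,m_j .
\end{equation*}
Hence $\sigma(y)=6(m_2-m_1^2)$. This is positive, since $\pi$ is a point mass only if $\varphi$ is a M\"obius map. Also,
\begin{align*}
\sigma'(y)&=\frac{\varphi''''}{\varphi'}-4\frac{\varphi''\varphi'''}{(\varphi')^2}+3\Big(\frac{\varphi''}{\varphi'}\Big)^3
=-24\,(m_3-2m_1m_2+m_1^3)\\
&=-24\int u\,(u-m_1)^2\,d\pi(u)\le0 .
\end{align*}
The function $-\varphi(1/y)$ is also a Pick function on $(0,\infty)$, so its Schwarzian derivative $y^{-4}\sigma(1/y)$ is nonincreasing. Equivalently, $y^4\sigma(y)$ is nondecreasing.
\end{proof}

\begin{cor}
\label{cor:7.2}
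(a) Let $\varphi_-$ and $\varphi_+$ be Pick functions on $(0,\infty)$ which map $(0,\infty)$ onto itself and satisfy $\varphi_\pm'(0+)=\infty$. Define $G$ by $G(0)=0$ and $G(\pm\varphi_\pm(y))=y$. Then the conclusions of Theorem~\ref{thm:6.1} hold.

(b) Assume (H6), and suppose that $f_-^{-1}$ and $-f_+^{-1}$ extend to Pick functions on $(-1,1)$. Then the conclusions of Theorem~\ref{thm:6.2} hold.
\end{cor}
\begin{proof}
A function which is bounded near $0$ and has unbounded derivative there is not a M\"obius map. Part (a) therefore follows from Lemma~\ref{lem:7.1}. In part (b), the functions $\pm f_\pm^{-1}\circ\mu$ are Pick functions on $(0,\infty)$, and they are not M\"obius maps because $f'(c)=0$. Their Schwarzian derivatives are the functions $\sigma$ in \eqref{6.4}. So (H7) follows from Lemma~\ref{lem:7.1}.
\end{proof}

The functions allowed in part (a) include $y^{1/\ell}$ for $\ell>1$, and they are closed under sums, positive multiples, and compositions. The two sides may be chosen independently. The choice $\varphi_\pm(y)=y^{1/\ell_\pm}$ gives the family $|x|^{\ell_\pm}-a$ of \cite{LSvS}, for all $\ell_\pm>1$ and all itineraries. Two other choices are
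\begin{equation*}
\varphi(y)=\Big(\frac{\sqrt{1+4\lambda y}-1}{2\lambda}\Big)^{1/2}\quad(\lambda>0),
\qquad
\varphi(y)=\int_0^1y^\gamma\,d\gamma=\frac{y-1}{\ln y}.
\end{equation*}
The first gives $G(x)=x^2+\lambda x^4$. The second gives a map which vanishes to infinite order at its critical point. Any pair $\varphi_\pm$ as in (a), together with any $c\in(0,1)$, also yields a map as in (b), defined by
\begin{equation*}
f_-^{-1}(t)=c-c\,\frac{\varphi_-(1-t)}{\varphi_-(1)},\qquad
f_+^{-1}(t)=c+(1-c)\,\frac{\varphi_+(1-t)}{\varphi_+(1)} .
\end{equation*}

Hypothesis (H7) is often just as easy to check directly. Suppose that the derivative of an inverse branch of $f$ is a constant multiple of $(1-t^2)^{-\gamma}$, where $0<\gamma<1$. The critical point then has order $1/(1-\gamma)$ on that side, and the symmetric map with $\gamma=1/2$ is $\sin\pi x$. We find that
\begin{equation*}
\tau(t)=\frac{2\gamma\,[1+(1-\gamma)t^2]}{(1-t^2)^2},\qquad
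0<\frac{\tau'(t)}{\tau(t)}=\frac{2(1-\gamma)t}{1+(1-\gamma)t^2}+\frac{4t}{1-t^2}<\frac{4}{1-t},
\end{equation*}
so Theorem~\ref{thm:6.2} applies.

\begin{remark}
\label{rem:7.1}
For the maps just considered, and for the power laws, we have $f''<0$ on $(0,1)\setminus\{c\}$, and the inequalities in \eqref{1.2} are strict. Hypotheses (H6) and (H7) therefore persist under all sufficiently small $C^4$ perturbations supported in a fixed compact subset of $(0,1)\setminus\{c\}$. The perturbed families have monotone entropy on the whole parameter interval, although in general they have no holomorphic extension.
\end{remark}

\end{document}
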